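\documentclass[11pt]{amsart}
\usepackage{amssymb}
\title{Determinacy from a measurable $\omega_1$ and a J\'onsson $\omega_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\lr}{L(\mathbb{R})}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\om}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\upharpoonright}
\newcommand{\ins}{\unlhd}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\pow}{\mathcal{P}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\swapnumbers
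\newtheorem{claim}{Claim}
\newtheorem{case}{Case}

\begin{document}

\begin{abstract}
Assume $\ZF+\DC$ and that $\om_1$ is measurable. We show that if $\om_2$ is
J\'onsson, or is singular, then $\AD$ holds in $\lr$. Hence, in $\lr$,
determinacy is equivalent to the measurability of $\om_1$ and $\om_2$, and
$\ZF+\DC+$``$\om_1$ and $\om_2$ are measurable'' is equiconsistent with
infinitely many Woodin cardinals.
\end{abstract}
\maketitle

\section{Introduction}

Assume $\ZF+\DC$ and that $\om_1$ is measurable. We will show that unless
$\lr$ satisfies $\AD$, the cardinal $\om_2$ behaves as it does under choice:
it is regular and carries a J\'onsson algebra. So the large cardinal
properties which $\AD$ gives to the first two uncountable cardinals already
imply $\AD^{\lr}$. This determines the exact consistency strength of their
both being measurable.

The background is as follows. Solovay proved from $\AD$ that $\om_1$ and
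$\om_2$ are measurable. Under $\AD+V=\lr$, Steel extended this to all
uncountable regular $\kappa<\Theta$ (see \cite[8.27]{outline}), and Jackson,
Ketchersid, Schlutzenberg and Woodin \cite{jksw} proved that all uncountable
cardinals below $\Theta$ are J\'onsson. Their paper records Schindler's
question about the consistency strength of that conclusion.

In the converse direction, Kechris and Woodin \cite{kw} showed that $\lr$
satisfies $\AD$ if it has strong partition cardinals cofinally in $\Theta$.
Schindler's work \cite{successive}, together with \cite{js}, gives one Woodin
cardinal from two successive weakly compact or singular cardinals. Busche and
Schindler \cite{bs} reached the strength of $\AD$ from hypotheses on all
cardinals. The closest earlier result is due to Trang and Wilson \cite{tw}.
They derived $\AD^{\lr}$ from the failure of $\square_{\om_1}$ together with a
countably complete fine measure on $\pow_{\om_1}(\RR)$. We need only a measure
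on $\om_1$.

The proof is an instance of Woodin's core model induction. At each step one
has a core model $K$, relativized to an operator $F$, and must show that $K$
is the same in all the models $\HOD_X$. If $F$ were defined on all sets, this
would follow from Vop\v{e}nka's theorem and the generic absoluteness of $K$.
Our hypotheses do not extend $F$ as far as the Vop\v{e}nka algebra; they are
compatible with $V=\lr$, where even $\RR^\#$ is missing. The new ingredient,
Lemma \ref{techlem}, replaces genericity by a Suslin representation for each
stage of Steel's inductive definition of $K$. The representation comes from
direct limits of mice. That idea is borrowed from the Steel--Woodin analysis
of $\HOD$, and our use of background models to prove wellfoundedness is in the
spirit of \cite{mo}.

We now fix some terminology. A cardinal $\kappa$ is \textit{J\'onsson} if each
structure on $\kappa$ in a countable language has a proper elementary
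substructure of size $\kappa$. Measurable cardinals are J\'onsson in $\ZF$, as
one sees by constructing from the measure and the structure.

An \textit{operator} is one of the usual operators of the core model
induction. That is, it is Jensen's $J$, or the operator feeding in an
$\om_1$-iteration strategy with hull condensation, or is obtained from these
by finitely many passages from $F$ to an $F$-mouse operator. It is defined on
the countable self-wellordered sets above some real. An \textit{$F$-premouse}
is wellfounded and has its successor steps given by $F$. Iterability requires
all iterates to be $F$-premice. See \cite{cmi,opmice,hybrid} for these
notions. As in \cite{pfa,bs,tw}, we use the core model theory of \cite{cmip}
in its relativization to $F$-premice. The results we quote are stated in
\ref{Kfacts}, \ref{enlarge}, \ref{neeman} and \ref{cmifacts}.

The \textit{graph} of $F$ is the set of reals coding pairs $(b,F(b))$. We call
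$F$ \textit{Suslin} if its graph is Suslin and co-Suslin. Let $\theta$ be the
theory $\ZFC+$``there is a Woodin cardinal'', where in a premouse Woodinness
is to be witnessed by extenders on the sequence. An $F$-premouse is
\textit{small} if none of its initial segments satisfies $\theta$. A
\textit{candidate} over $a$ is a sound $F$-premouse over $a$, projecting to
$a$, which is minimal subject to having a proper segment satisfying $\theta$.
We write $F^+(a)$ for the $\om_1$-iterable candidate over $a$, if there is
one. When $\om_1$ is measurable, such a mouse is $(\om_1+1)$-iterable, and so
is unique.

\section{Main Results}

\begin{thm}\label{mainthm}
Assume $\ZF+\DC$. Suppose that $\om_1$ is measurable and that $\AD$ fails in
$\lr$. Then:
\begin{itemize}
\item[\textup{(a)}] $\om_2$ is the successor of $\om_1^V$ in some inner model
of $\ZFC$.
\item[\textup{(b)}] $\om_2$ is regular and is not J\'onsson.
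\end{itemize}
\end{thm}

This gives a converse to the theorems of Solovay, of Steel, and of
\cite{jksw}.

\begin{cor}\label{equiv}
Assume $\ZF+\DC+V=\lr$. The following are equivalent:
\begin{itemize}
\item[\textup{(a)}] $\AD$.
\item[\textup{(b)}] $\om_1$ and $\om_2$ are measurable.
\item[\textup{(c)}] $\om_1$ is measurable and $\om_2$ is J\'onsson.
\item[\textup{(d)}] $\Theta>\om_2$ and every uncountable regular
$\kappa<\Theta$ is measurable.
\item[\textup{(e)}] $\Theta>\om_2$, $\om_1$ is measurable, and every
uncountable cardinal $\kappa<\Theta$ is J\'onsson.
\end{itemize}
\end{cor}

\begin{proof}
By the results recalled above, (a) implies the other statements. Each of
(b)--(e) implies that $\om_1$ is measurable and that $\om_2$ is J\'onsson or
singular. So each implies (a), by Theorem \ref{mainthm}.
\end{proof}

\begin{cor}\label{equicon}
For each of \textup{(b)--(e)} above, the theory $\ZF+\DC$ together with that
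statement is equiconsistent with $\ZFC+$``there are infinitely many Woodin
cardinals''.
\end{cor}

\begin{proof}
Each of these theories proves $\AD^{\lr}$, by Theorem \ref{mainthm}. Under
$\AD$, each holds in $\lr$, by \cite{dc} and Corollary \ref{equiv}. Now apply
Woodin's equiconsistency theorem for $\AD$ (see \cite{kow}).
\end{proof}

Clause (e) answers the version below $\Theta$ of Schindler's question when
$\DC$ holds, $\Theta>\om_2$ and $\om_1$ is measurable, as they do in the
setting of \cite{jksw}. We do not settle the question without these
assumptions. In particular we leave open:

\begin{ques}
Assume $\ZF+\DC$ and that $\om_1$ and $\om_2$ are J\'onsson. Must $\AD$ hold
in $\lr$?
\end{ques}

Theorem \ref{mainthm} is immediate from the next two lemmas. In both, and for
the rest of the paper, we assume $\ZF+\DC+$``$\om_1$ is measurable''.

\begin{lem}\label{firstlem}
Let $F$ be a Suslin operator, and suppose that $F^+(a)$ does not exist for
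some $a$ in its domain. Then \textup{(a)} and \textup{(b)} of Theorem
\ref{mainthm} hold.
\end{lem}

\begin{lem}\label{secondlem}
Suppose that $F^+$ is total for every Suslin operator $F$. Then $\AD$ holds in
$\lr$.
\end{lem}

Most of the work goes into \ref{firstlem}. For \ref{secondlem} we arrange the
core model induction so that each operator is known to be Suslin before it is
used.

\section{Analysis of strong mice}

In this section we prove Lemma \ref{techlem}. Fix $F$ and $a$ as in
\ref{firstlem}. ``Premouse'' will mean ``$F$-premouse over $a$''. To lighten
the notation we treat $a$ as a real; in general one considers only cardinals
above $a$, with $a$ itself as the first stage. We write $M|\gamma$ for the
level of $M$ of height $\gamma$, and $M||\gamma$ for that level without its
top extender.

Let $\Omega=\om_1^V$, and let $\mu$ be a countably complete nonprincipal
ultrafilter on $\Omega$. Let $T$ be a set of ordinals coding an enumeration of
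$a$ and trees for the graph of $F$ and its complement.

\begin{rem}\label{bad}
We first describe failures of iterability. Let $\sU$ be a countable putative
normal tree whose models, except perhaps the last, are premice. Suppose $\sU$
is on a candidate, or on a phalanx of small premice each having a largest
cardinal and no Woodin cardinal.

Suppose $\sU$ has limit length, and $b$ is a cofinal branch whose model is a
premouse. Then the $Q$-structure for $b$ exists. It has no extender indexed
above $\delta(\sU)$, since such an extender would contradict smallness, or the
minimality of the candidate. So it is the $Q$-structure found in the
$F$-hierarchy above $M(\sU)$, and it appears at the latest just after the
first level of that hierarchy satisfying $\ZFC$. That level is countable,
since $\Omega$ is measurable. At most one cofinal branch has this
$Q$-structure.

Call $\sU$ \textit{bad} if either it has a last model which is not a premouse,
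or it has limit length and no cofinal branch has such a $Q$-structure. Then
$\om_1$-iterability is equivalent to the absence of bad trees.

Given a code for the relevant segment of the $F$-hierarchy, the nonexistence
of the branch is $\Pi^1_1$. So ``$x$ codes a bad tree'' is the projection of a
countable Boolean combination of $\Pi^1_1$ sets and continuous preimages of
the graph of $F$. This remark applies to every operator.
\end{rem}

\begin{dfn}
For a set $X$ of ordinals, let $H_X=\HOD_{\mu,T,X}$, and let
$H_0=H_\emptyset$. A \textit{host} is a model $H_X[g]$, where $g\in V$ is
$H_X$-generic for a (possibly trivial) poset in $V_\Omega^{H_X}$.
\end{dfn}

Every host $H$ contains $H_0$ and satisfies $\ZFC+$``$\Omega$ is
measurable''. The elements of $V_\Omega^H$ are countable in $V$, so each of
them is countable in some host $H[g]$.

\begin{rem}\label{abs}
Let $H$ be a host. Call a condition on reals \textit{Suslin over $H$} if it
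defines, in $V$, the projection of a tree belonging to $H$. Such a condition
has a solution in $H$ if it has one in $V$. These conditions are closed under
existential real quantifiers, and under countable unions and intersections
whose sequence of trees lies in $H$.

In particular, $H$ is closed under $F$ below $\Omega$ and defines it there.
Being a code for a premouse, or for a bad tree, is Suslin over $H$. Suppose
also that $\alpha$ is countable in $H$ and that
$\langle\sN_c\rangle_{c<\lambda}\in H$ is a sequence of transitive structures.
Then the following is Suslin over $H$: $x$ codes a structure which embeds
elementarily into some $\sN_c$, by a map fixing $\alpha$ pointwise.
\end{rem}

Consider the $K^c$ construction relative to $F$ in a host. If some level were
not small, the construction would produce a candidate with no bad tree in the
host. By \ref{abs} it would have none in $V$, and $F^+(a)$ would exist. So all
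levels are small, and $K^c$ has no Woodin cardinal. Thus each host $H$ has a
core model $K^H$, of height $\Omega$.

Work in a host, and let $\alpha$ be an infinite cardinal of $K$. An
\textit{$\alpha$-premouse} is a small passive premouse $M\models\ZFC^-$, with
a largest cardinal and no Woodin cardinal, such that $\alpha$ is a cardinal of
$M$ and $M|\alpha=K|\alpha$. For $Q$ and $M$ agreeing below $\alpha$, trees on
the phalanx $(Q,M,\alpha)$ use extenders of length $>\alpha$, starting from
$M$, and apply those with critical point $<\alpha$ to $Q$.

A \textit{witness} is the transitive collapse $W$ of a thick hull of $K^c$
such that $K|(\alpha^+)^K\ins W$ and $W$ has the hull and definability
properties at all ordinals $\leq(\alpha^+)^K$. A countable $\alpha$-premouse
$M$ is \textit{$\alpha$-strong} if there are a normal tree $\sT$ on $W$ of
length $<\Omega$, using only extenders of length $>\alpha$, and an elementary
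embedding of $M$ into a set-sized initial segment of the last model of $\sT$
which is the identity on $\alpha$. This does not depend on the witness $W$.

\begin{fact}[Steel {\cite[\S\S3--6, 8]{cmip}}]\label{Kfacts}
The following hold in each host $H$.
\begin{itemize}
\item[\textup{(a)}] Witnesses exist, and $K^{H[g]}=K^H$ for every host $H[g]$.
\item[\textup{(b)}] There is a normal measure $\nu$ on $\Omega$ such that
$(\gamma^+)^K=\gamma^+$ for $\nu$-almost all $\gamma$. Every iterable weasel
with this property is universal. $K$ embeds elementarily into every universal
weasel, and has no nontrivial elementary embedding into itself.
\item[\textup{(c)}] If $M$ is $\alpha$-strong, then
$M||(\alpha^+)^M=K||(\alpha^+)^M$.
\item[\textup{(d)}] For a countable $\alpha$-premouse $M$, the following are
equivalent:
\begin{itemize}
\item[\textup{(i)}] $M$ is $\alpha$-strong.
\item[\textup{(ii)}] $(W,M,\alpha)$ is $(\Omega+1)$-iterable.
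\item[\textup{(iii)}] There is no bad tree on $(Q,M,\alpha)$ for any countable
$\alpha$-premouse $Q$ which embeds elementarily into a level of $W$, fixing
$\alpha$ pointwise.
\item[\textup{(iv)}] There is no bad tree on $(Q,M,\alpha)$ for any countable
$\alpha$-premouse $Q$ which is $\beta$-strong for all infinite $K$-cardinals
$\beta<\alpha$.
\end{itemize}
\end{itemize}
\end{fact}

Part (d) is the inductive definition of $K$ \cite[6.11, 6.14]{cmip}. As usual,
$(\alpha^+)^M$ is the height of $M$ if $\alpha$ is its largest cardinal.

We also need the construction by which Steel proves these phalanxes iterable.
Recall from \cite[\S9]{cmip} that a \textit{coarse premouse} $R$ is a
countably closed transitive model of a fragment of $\ZFC$, with a
distinguished inaccessible $\delta^R$. A \textit{cutoff point} of $R$ is a
$\xi$ such that $V_\xi^R$ is again a coarse premouse. In our setting $R$ also
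carries a predicate for $F$, which is correct in countable hulls of $R$.

A \textit{realization} of a countable premouse $M$ of degree $k$ is a triple
$(R,Y,\pi)$. Here $Y=\mathfrak{C}_k(\sN_\xi)^R$ is a core of a level of the
$K^c$ construction of $R$, and $\pi\colon M\to Y$ is a weak $k$-embedding. For
$\alpha$-premice, $k=\om$ and $\pi$ is elementary. We use three further terms.
\begin{itemize}
\item[-] The \textit{rank} of the realization is
$(\mathrm{OR}\cap R,\xi,k)$. Ranks are ordered lexicographically.
\item[-] It has \textit{room $n$} if $R$ has at least $\delta^R\cdot n$ cutoff
points.
\item[-] Two realizations \textit{agree below $\alpha$} if their maps agree on
$\alpha$ and, letting $\eta=\sup\pi``\alpha$, their targets agree below $\eta$
and their coarse premice have the same $V_\eta$.
\end{itemize}

\begin{fact}[Steel {\cite[\S9]{cmip}}]\label{enlarge}
In a host, let $Q,M$ be countable $\alpha$-premice with realizations $r_Q$ and
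$r_M=(R,Y,\pi)$ which have room $1$ and agree below $\alpha$. Then there is no
bad tree on $(Q,M,\alpha)$. Moreover, let $\sU$ be a countable tree on this
phalanx with last model $N$.
\begin{itemize}
\item[\textup{(a)}] If $N$ is above $M$, then $N$ has a realization
$(R,Y',\pi')$ agreeing with $r_M$ below $\alpha$. If the main branch drops, it
has smaller rank than $r_M$. Otherwise $Y'=Y$ and $\pi=\pi'\circ i^{\sU}$.
\item[\textup{(b)}] Suppose $\sU$ is nontrivial and the realization of the
root of $N$ has room $n+1$. Then $N$ has a realization $(R',Y',\pi')$ with
room $n$, agreeing with $r_M$ below $\alpha$, such that $R'\in R$.
\end{itemize}
\end{fact}

This is \cite[9.14]{cmip} together with the enlargement lemma by which it is
proved. To put the phalanx in the form used there, list one copy of $Q$ for
each $K$-cardinal $\beta<\alpha$, to receive the extenders with critical point
$\beta$. The alternative of a realizable maximal branch not chosen by $\sU$ is
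excluded by the uniqueness in \ref{bad}. Parts (a) and (b) are the
``survival'' and ``break point'' cases of that lemma, and the enumeration of
$\sU$ can be chosen to put us in either case. We have also recorded unused
room. Each new coarse premouse is made from a cutoff segment of the one at its
tree predecessor, so a reserve of $\delta\cdot n$ cutoff points at a root is
passed along all branches above it.

Now suppose $\alpha$ is countable in the host. Fix a witness $W$ and the
uncollapse map $\sigma\colon W\to K^c$. Call a realization $(R,Y,\pi)$ of an
$\alpha$-premouse \textit{anchored} if it has room $1$ and, for
$\eta=\sup\sigma``\alpha$,
\[ \pi\rest\alpha=\sigma\rest\alpha,\qquad Y||\eta=K^c||\eta,\qquad
V_\eta^R=V_\eta. \]

\begin{lem}\label{anchor}
In this situation, let $M$ and $Q$ be countable $\alpha$-premice.
\begin{itemize}
\item[\textup{(a)}] $M$ is $\alpha$-strong iff it has an anchored realization.
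In that case it has one with room $2$.
\item[\textup{(b)}] Let $Q$ be $\alpha$-strong and let $r=(R,Y,\pi)$ be an
anchored realization of $M$. Let $\sU$ be a countable tree on $(Q,M,\alpha)$
with last model $N'$, and let $N\ins N'$ be an $\alpha$-premouse. If $N=N'$ is
above $M$ and the main branch does not drop, then $N$ has an anchored
realization $(R,Y,\pi')$ with $\pi=\pi'\circ i^{\sU}$. In all other cases, $N$
has an anchored realization of smaller rank than $r$.
\end{itemize}
\end{lem}

\begin{proof}
Note first that a realization of a premouse restricts to one of any proper
initial segment. The restriction has the same coarse premouse and smaller
rank, because proper segments of $Y$ occur earlier in the construction.

(a) Let $P$ be a countable hull of a level of $W$, as in \ref{Kfacts}(d)(iii).
Composing the hull embedding with $\sigma$, and taking a large enough rank
initial segment of the host, we get an anchored realization of $P$ with room
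$3$. So if $M$ has an anchored realization, then by \ref{enlarge} there is no
bad tree on $(P,M,\alpha)$. Hence $M$ is $\alpha$-strong.

Conversely, let $\sT$ show that $M$ is $\alpha$-strong. Regard $\sT$ as a tree
on $W|\gamma$, for a large successor cardinal $\gamma$ of $W$, and take a
countable hull containing $M\cup\{M\}$. This gives $P$ as above and a
countable tree on $P$, such that $M$ embeds into a segment of its last model
with $\alpha$ fixed pointwise. View this as a tree on $(P,P,\alpha)$. If it is
nontrivial, apply \ref{enlarge}(b) with $n=2$. Restricting and composing gives
the required realization of $M$.

(b) By (a), give $Q$ an anchored realization with room $2$. If $N'$ is above
$M$, use \ref{enlarge}(a). If $N'$ is above $Q$, use \ref{enlarge}(b) with
$n=1$; the rank then decreases because $R'\in R$. Finally restrict to $N$.
\end{proof}

The next lemma is a standard use of the hull and definability properties.

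\begin{lem}\label{compare}
In the same situation, let $M,M'$ be countable and $\alpha$-strong. After
possibly exchanging $M$ and $M'$, there are a countable $\alpha$-strong $Q$
and countable trees $\sU$ on $(Q,M,\alpha)$ and $\sU'$ on $(Q,M',\alpha)$,
with last models $N\ins N'$, such that $N$ is above $M$ and the branch from
$M$ to $N$ does not drop.
\end{lem}

\begin{proof}
Compare $(W,M,\alpha)$ with $(W,M',\alpha)$, using \ref{Kfacts}(d)(ii). By
symmetry we may assume that the last models satisfy $N\ins N'$ and that the
branch to $N$ does not drop. If the comparison lasts $\Omega$ steps, the usual
termination argument shows that the embedding into $N$ sends no ordinal
$<\Omega$ to an ordinal $\geq\Omega$.

Suppose $N$ is above $W$. Then $N$ is a weasel in which $\Omega$ is thick, so
it computes $\gamma^+$ correctly for stationarily many inaccessible $\gamma$.
It follows that the other side cannot iterate a set-sized premouse past $N$.
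So $N'=N$, and $N'$ is also above $W$, with no drop.

Let $i,i'\colon W\to N$ be the two embeddings. They have a thick class of
common fixed points, and their critical points are below $\alpha$. By the
definability property they have the same critical point $\kappa$. By the hull
property at $\kappa$, the sets $i(B)$ and $i'(B)$ agree below
$\min(i(\kappa),i'(\kappa))$ for all $B\in\pow(\kappa)^W$. So the first
extenders on the two branches are compatible, which is impossible in a
comparison.

Thus $N$ is above $M$, and the comparison has length $<\Omega$. Replace $W$ by
$W|\gamma$ for a large successor cardinal $\gamma$ of $W$, and take a
countable hull containing $M\cup M'\cup\{M,M'\}$.
\end{proof}

We now return to $V$. Let $C$ be the set of infinite cardinals of $K^{H_0}$,
and define $\alpha$-premice using $K^{H_0}$. By recursion on $\alpha\in C$,
let $S_\alpha$ be the set of countable $\alpha$-premice $M$ with the following
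property:
\begin{quote}
there is no bad tree on $(Q,M,\alpha)$ for any countable $\alpha$-premouse $Q$
which belongs to $S_\beta$ for all $\beta\in C\cap\alpha$.
\end{quote}
This is the inductive definition of $K$, evaluated using all the reals of $V$.
The following lemma shows that every host evaluates it correctly.

\begin{lem}\label{techlem}
For every $\alpha\in C$:
\begin{itemize}
\item[\textup{(1)}] For every host $H$, $\alpha$ is a cardinal of $K^H$ and
$K^H|\alpha=K^{H_0}|\alpha$.
\item[\textup{(2)}] If $H$ is a host and $M$ is an $\alpha$-premouse countable
in $H$, then $M\in S_\alpha$ iff $H\models$``$M$ is $\alpha$-strong''.
\item[\textup{(3)}] There is a sequence
$\langle\sN^\alpha_c\rangle_{c<\lambda_\alpha}\in H_0$ of transitive
structures, definable uniformly from $\mu,T,\alpha$, such that a countable
$\alpha$-premouse is in $S_\alpha$ iff it embeds elementarily into some
$\sN^\alpha_c$ by a map fixing $\alpha$ pointwise.
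\end{itemize}
In particular, all hosts have the same core model.
\end{lem}

\begin{proof}
We argue by induction on $\alpha$. Statement (1) is trivial at the least
element of $C$ and at limit points of $C$. So assume (1)$_\alpha$, and all
three statements below $\alpha$. We prove (2)$_\alpha$, then (3)$_\alpha$, and
then (1) at the next element of $C$.

For (2)$_\alpha$, fix $H$ and $M$. By \ref{Kfacts}(d)(iv) and (2) below
$\alpha$, $M$ fails to be $\alpha$-strong in $H$ iff $H$ contains codes for an
$\alpha$-premouse $Q\in\bigcap_{\beta\in C\cap\alpha}S_\beta$ and a bad tree
on $(Q,M,\alpha)$. Now $\alpha$ is countable in $H$. So by (3) below $\alpha$
and \ref{abs}, this condition on the codes is Suslin over $H$. It therefore
has a solution in $H$ iff it has one in $V$, that is, iff $M\notin S_\alpha$.

We turn to (3)$_\alpha$. Write $S=S_\alpha$. ``For almost all $y$'' will mean
``for all reals $y$ in some Turing cone''. We use only that the cone filter is
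countably complete. Any given hereditarily countable set is hereditarily
countable in $H_y$ for almost all $y$. In $H_y$, define anchored realizations
using the least choice of $K^c$, $W$ and $\sigma$ in its canonical wellorder.

For $M\in S$, let $r_y(M)$ be the least rank of an anchored realization of $M$
in $H_y$. This exists for almost all $y$, by (2)$_\alpha$ and \ref{anchor}(a).
For the same reasons, a countable $\alpha$-premouse with an anchored
realization in some $H_y$ belongs to $S$.

Let $M,N\in S$, and let $j\colon M\to N$ be elementary and the identity on
$\alpha$. Call $j$ \textit{conservative} if for almost all $y$, whenever
$(R,Y,\pi)$ is an anchored realization of $M$ in $H_y$, there is an anchored
realization $(R,Y,\pi')$ of $N$ in $H_y$ with $\pi=\pi'\circ j$. We then call
$N$ a \textit{conservative extension} of $M$. In this case $r_y(M)=r_y(N)$ for
almost all $y$. Identity maps are conservative, as are compositions of
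conservative maps.

\begin{claim}\label{limits}
Let $j_n\colon M_n\to M_{n+1}$ be conservative for each $n<\om$. Then the
direct limit $M_\om$ is wellfounded and belongs to $S$, and the maps
$M_n\to M_\om$ are conservative.
\end{claim}

\begin{proof}
For almost all $y$, the whole chain is countable in $H_y$ and each $j_n$ has
the required property there. In $H_y$, take an anchored realization
$(R,Y,\pi_n)$ of $M_n$. Choose anchored realizations $(R,Y,\pi_m)$ of $M_m$,
for $m>n$, with $\pi_{m+1}\circ j_m=\pi_m$. These induce an elementary
embedding of $M_\om$ into $Y$. It is an anchored realization through which
$\pi_n$ factors.
\end{proof}

Write $M\equiv M'$ if $r_y(M)=r_y(M')$ for almost all $y$, and $M<M'$ if
$r_y(M)<r_y(M')$ for almost all $y$. By $\DC$, the relation $<$ is
wellfounded.

\begin{claim}\label{classes}
Let $M,M'\in S$. Then $M<M'$, or $M'<M$, or $M$ and $M'$ have a common
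conservative extension.
\end{claim}

\begin{proof}
Apply \ref{compare} in a host in which $M$ and $M'$ are countable. By symmetry
assume no exchange is needed, and let $Q,\sU,\sU',N,N'$ be the result. By
(2)$_\alpha$ we have $Q\in S$, so $Q$ is $\alpha$-strong in almost every
$H_y$. We may therefore apply \ref{anchor}(b) to these same two trees in
almost every $H_y$.

Applied to $\sU$, it shows that $N\in S$ and that $i^{\sU}\colon M\to N$ is
conservative. If $N=N'$ is above $M'$ and the main branch of $\sU'$ does not
drop, then $i^{\sU'}$ is also conservative. Otherwise, for almost all $y$,
\[ r_y(M)=r_y(N)<r_y(M'). \qedhere \]
\end{proof}

So the $\equiv$-classes are wellordered by $<$, and any two members of a class
have a common conservative extension. We next form a direct limit of each
class. Conservative maps need not commute, so we first assign canonical values
to ordinals.

For $M,N\in S$ and ordinals $\xi\in M$ and $\zeta\in N$, put
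$(N,\zeta)\prec(M,\xi)$ iff $\zeta<j(\xi)$ for some conservative
$j\colon M\to N$. By Claim \ref{limits} and $\DC$, this relation is
wellfounded. Let $\rho_M(\xi)$ be the rank of $(M,\xi)$ in it. Then:
\begin{itemize}
\item[-] $\rho_M$ is strictly increasing, since the identity is conservative.
\item[-] $\rho_M(\xi)=\xi$ for $\xi<\alpha$, by induction on $\xi$.
\item[-] $\rho_N(j(\xi))\leq\rho_M(\xi)$ for conservative $j\colon M\to N$,
since every predecessor of $(N,j(\xi))$ is a predecessor of $(M,\xi)$.
\end{itemize}
Call $(M,\xi)$ \textit{stable} if the last inequality is an equality for every
conservative $j$. Call $M$ stable if $(M,\xi)$ is stable for all $\xi$.

\begin{claim}\label{stable}
Any countably many members of one class have a common stable conservative
extension.
\end{claim}

\begin{proof}
They have a common conservative extension $M_0$, by Claims \ref{limits} and
\ref{classes}. Given any $(M,\xi)$, choose a conservative $j\colon M\to N$
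minimizing $\rho_N(j(\xi))$. Then $(N,j(\xi))$ is stable. Also, conservative
maps send stable pairs to stable pairs. So by $\DC$ and bookkeeping there is a
conservative $\om$-chain starting from $M_0$, in which every ordinal of every
model is eventually sent to a stable pair. Its direct limit is as required, by
Claim \ref{limits}.
\end{proof}

Let $D_c$ be the set of all tuples
\[ (\varphi,\rho_M(\xi_1),\ldots,\rho_M(\xi_n)) \]
such that $M$ is a stable member of the $c$-th class and
$M\models\varphi(\xi_1,\ldots,\xi_n)$. Any two stable members $M,M'$ have
conservative maps $j,j'$ into a stable $N$, and then
\[ \rho_M=\rho_N\circ j\quad\text{and}\quad\rho_{M'}=\rho_N\circ j'. \]
So the diagrams making up $D_c$ form a directed system under inclusion. Every
element of a premouse is definable from an ordinal. Hence $D_c$ determines a
structure $\sN^\alpha_c$, and each $\rho_M$ extends to an elementary embedding
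$M\to\sN^\alpha_c$.

By Claim \ref{stable}, every countable subset of $\sN^\alpha_c$ lies in the
range of one of these embeddings. So $\sN^\alpha_c$ is wellfounded, and we
take it to be transitive. The embeddings are still the identity on $\alpha$.
Each $D_c$ is essentially a set of ordinals, and the sequence of all the $D_c$
was defined from $\mu,T,\alpha$ alone. So the sequence of the $\sN^\alpha_c$
belongs to $H_0$.

If $M\in S$, then $M$ has a stable conservative extension, so it embeds into
some $\sN^\alpha_c$ as required. Conversely, suppose a countable
$\alpha$-premouse $M$ embeds into $\sN^\alpha_c$, fixing $\alpha$ pointwise.
The range is countable, so the embedding factors through a stable $N\in S$. In
a host where the resulting map $M\to N$ is countable, $N$ is $\alpha$-strong,
and hence so is $M$. So $M\in S$ by (2)$_\alpha$. This proves (3)$_\alpha$.

Finally, let $H,H'$ be hosts and let $\gamma=(\alpha^+)^{K^H}$. Let $M$ be a
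level of $K^H$ whose height is a successor cardinal of $K^H$ above $\gamma$.
By \ref{Kfacts}(a), $M$ is countable and $\alpha$-strong in some $H[g]$. So
$M\in S$, and $(\alpha^+)^M=\gamma$.

Choose $H'[g']$ in which $\gamma$ is countable. By (3)$_\alpha$, the condition
``$M'\in S$ and $(\alpha^+)^{M'}=\gamma$'' is Suslin over $H'[g']$. So it has
a solution $M'$ there. By (2)$_\alpha$ and \ref{Kfacts}(a),(c),
\[ M'||\gamma=K^{H'}||\gamma, \]
and in particular $\gamma\leq(\alpha^+)^{K^{H'}}$. Applying \ref{Kfacts}(c) in
a host where both $M$ and $M'$ are countable gives $M||\gamma=M'||\gamma$. By
symmetry, $K^H$ and $K^{H'}$ have the same successor of $\alpha$ and agree up
to it. This completes the induction.
\end{proof}

\section{Main proofs}

\begin{proof}[Proof of Lemma \ref{firstlem}]
We keep the notation of the last section. Let $K$ be the common core model of
the hosts, and let
\[ \mathcal{A}=\{B\sub\Omega : B\cap\gamma\in K\text{ for all }
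\gamma<\Omega\}. \]
Put $B$ before $B'$ if $B\cap\gamma$ precedes $B'\cap\gamma$ in the canonical
wellorder of $K$ for $\mu$-almost all $\gamma$. This is a wellorder of
$\mathcal{A}$, definable from $\mu$ and $T$. So $\mathcal{A}\sub H_0$.

Let $H$ be a host, and let $j^H$ be its ultrapower embedding by the measure of
\ref{Kfacts}(b). Since $j^H(K)|\Omega=K$, every subset of $\Omega$ in $j^H(K)$
belongs to $\mathcal{A}$. Therefore
\[ (\Omega^+)^H=(\Omega^+)^{j^H(K)}\leq(\Omega^+)^{H_0}. \]
Every ordinal below $\om_2$ has size at most $\Omega$ in some host. It follows
that $(\Omega^+)^H=\om_2$ for every host $H$. This gives (a). It also shows
that $\om_2$ is regular, since a short cofinal subset would belong to a host.

Suppose $\om_2$ is J\'onsson. Let $K^*=j^{H_0}(K)|\om_2$, and let $X$ be a
proper elementary substructure of $K^*$ of size $\om_2$. Work in the host
$H=H_{X\cap\om_2}$, and let $\pi\colon\bar K\to K^*$ be the uncollapse of $X$.
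Then $\bar K$ has height $\om_2$, so its largest cardinal $\pi^{-1}(\Omega)$
must be $\Omega$. Also $\Omega\not\sub X$, as otherwise $X$ would be
transitive and equal to $K^*$. So $W=\bar K|\Omega$ is an iterable weasel, and
$\pi\rest W\colon W\to K$ is elementary and not surjective.

If $B\in\pow(\Omega)\cap\bar K$, then all proper initial segments of $B$ are
in $W$, so
\[ B=j^H(B)\cap\Omega\in j^H(W). \]
Hence $j^H(W)$ computes $\Omega^+$ correctly, and so $W$ computes almost all
successors correctly. By \ref{Kfacts}(b), $W$ is universal, and there is an
elementary $k\colon K^H\to W$. But $K^H=K$. So $\pi\circ k$ is a nontrivial
elementary embedding of $K^H$ into itself, contradicting \ref{Kfacts}(b).
\end{proof}

\begin{rem}
By the Schimmerling--Zeman theorem \cite{sz}, in its relativization to $F$,
the model $j^{H_0}(K)$ has a $\square_\Omega$-sequence. This is a
$\square_{\om_1}$-sequence in $V$. So a measurable $\om_1$ and the failure of
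$\square_{\om_1}$ also imply $\AD^{\lr}$, which strengthens the theorem of
\cite{tw} quoted in the introduction. We make no use of this.
\end{rem}

We now prepare for Lemma \ref{secondlem}. For $A\sub\RR^2$, let $\Game A$ be
the set of $x$ such that player I wins the game with payoff $A_x$.

\begin{dfn}
An operator $F$ \textit{captures} a pointset $A$ if there is a formula
$\varphi$, with a parameter from the base of the cone, such that the following
holds. Whenever $M\models\ZFC$ is a countable $F$-premouse, $g$ is set-generic
over $M$ and $x\in M[g]$, we have $x\in A$ iff $(M[g],M)\models\varphi(x)$.

A pointclass $\Lambda$ is \textit{good} if:
\begin{itemize}
\item[(i)] It contains the $\boldsymbol{\Pi}^1_1$ sets, and is closed under
complements, countable unions and continuous preimages.
\item[(ii)] Each set in $\Lambda$ has a scale whose norm relations are in
$\Lambda$.
\item[(iii)] Each set in $\Lambda$ is captured by an operator whose graph is
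in $\Lambda$.
\end{itemize}
\end{dfn}

\begin{fact}\label{neeman}
\
\begin{itemize}
\item[\textup{(a)}] \textup{(Neeman \cite[Chapter 1]{neeman})} Let $F$ capture
$A\sub\RR^2$ via $\varphi$. Let $N\models\ZFC$ be a countable
$\om_1$-iterable $F$-premouse with a Woodin cardinal $\delta$. Let $g$ be
$N$-generic for a poset of rank $<\delta$, and let $x\in N[g]$. Then the game
$A_x$ is determined. Whether $x\in\Game A$ is decided over $(N[g],N)$ by a
formula depending only on $\varphi$.
\item[\textup{(b)}] \textup{(Moschovakis \cite[6E]{mosch})} If $\Lambda$
satisfies \textup{(i)} and \textup{(ii)} and all sets in $\Lambda$ are
determined, then $\Game\Lambda$ satisfies \textup{(ii)}.
\end{itemize}
\end{fact}

\begin{lem}\label{step}
Suppose $F^+$ is total for every Suslin operator $F$. If $\Lambda$ is good,
then all sets in $\Lambda$ are determined and $\Game\Lambda$ is good.
\end{lem}

\begin{proof}
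Let $A\sub\RR^2$ be in $\Lambda$, and let $F$ be as in (iii). By (i) and (ii),
$F$ is Suslin, so $F^+$ is total. Applying \ref{neeman}(a) to the segment of
$F^+(b)$ satisfying $\theta$, for $b$ containing $x$, shows that each $A_x$ is
determined. So all sets in $\Lambda$ are determined.

It follows that $\Game\Lambda$ is closed under complements. It is closed under
countable unions, since player I can use the first move to choose among
countably many games. It includes $\Lambda$, $\exists^{\RR}\Lambda$ and
$\forall^{\RR}\Lambda$. So (i) holds for $\Game\Lambda$, and (ii) holds by
\ref{neeman}(b).

For (iii), let $G$ be the operator given by the $F$-mouse operator $F^+$. As
usual, $G(M)$ stops at the first level of $F^+(M)$ which projects across $M$,
if there is one. A structure is $G(M)$ iff it is an $F$-premouse over $M$,
satisfies certain first order conditions, and has no bad tree. So by \ref{bad}
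the graph of $G$ is in $\forall^{\RR}\Lambda\sub\Game\Lambda$.

It remains to see that $G$ captures $\Game A$. Let $M\models\ZFC$ be a
countable $G$-premouse and let $x\in M[g]$. Let $\gamma$ be any cardinal of
$M$ such that the poset and a name for $x$ lie in $M|\gamma$. Then the next
level of $M$ is all of $F^+(M|\gamma)$. Its segment $N$ satisfying $\theta$ is
an iterable $F$-premouse with a Woodin cardinal above $\gamma$, and
$x\in N[g]$. So \ref{neeman}(a), applied at all large $\gamma$, gives a
uniform definition of $\Game A\cap M[g]$ over $(M[g],M)$.
\end{proof}

To start this process we use the standard analysis of the first failure of
determinacy in $\lr$. Say that a pair $(N,\Sigma)$ \textit{captures} $A$ if
$\Sigma$ is an $\om_1$-strategy for the countable model $N$, and there are a
Woodin cardinal $\delta$ of $N$ and a term $\tau\in N$ with the following
property. For each non-dropping iteration $i\colon N\to N'$ by $\Sigma$ and
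each $N'$-generic $h\sub\mathrm{Coll}(\om,i(\delta))$, we have
$i(\tau)^h=A\cap N'[h]$. Write $\sigma(\Gamma)$ for the $\sigma$-algebra
generated by $\Gamma$.

\begin{fact}\label{cmifacts}
Suppose $J_\beta(\RR)\models\AD$ and $J_{\beta+1}(\RR)\models\neg\AD$, where
$\beta>1$. Let $\Gamma=\pow(\RR)\cap J_\beta(\RR)$. Then one of the following
holds.
\begin{itemize}
\item[\textup{(a)}] Every set of reals in $J_{\beta+1}(\RR)$ is projective in
a set in $\sigma(\Gamma)$. Every set in $\Gamma$ has a scale each of whose
norms is in $\Gamma$. For any $A_n\in\Gamma$ \textup{(}$n<\om$\textup{)},
there are pairs $(N_n,\Sigma_n)$ capturing $A_n$, such that $\Sigma_n$ has
hull condensation and is coded by a set in $\sigma(\Gamma)$.
\item[\textup{(b)}] $\beta$ has uncountable cofinality,
$\boldsymbol{\Sigma}_1(J_\beta(\RR))$ has the scale property, and every set of
reals in $J_{\beta+1}(\RR)$ is projective in a
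$\boldsymbol{\Delta}_1(J_\beta(\RR))$ set. For each
$\boldsymbol{\Delta}_1(J_\beta(\RR))$ set $A$ there is a first order mouse
operator $b\mapsto M(b)$, defined on a cone, whose values have
$\om_1$-strategies in $J_\beta(\RR)$, with the following property. If
$h\sub\mathrm{Coll}(\om,b)$ is generic over $M(b)$, then $M(b)[h]$ uniformly
decides membership in $A$ for all reals recursive in the code for $b$ given by
$h$.
\end{itemize}
\end{fact}

The division into cases, and the assertions about scales and projective
definability, come from Steel's analysis \cite{scales} and the Kechris--Woodin
transfer theorem \cite{kw}; see \cite[\S1]{pfa} and \cite{cmi}. The mice are
Woodin's. In (a) there are two possibilities. If each set in $\Gamma$ has a
scale in $\Gamma$, the pairs are the coarse Woodin pairs of
\cite[\S10]{dmatm}, and their strategies are in $\Gamma$. Otherwise $\beta$
ends a weak gap or immediately follows a strong gap. Then one uses a suitable
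mouse whose strategy is guided by a self-justifying system of sets in
$\Gamma$. A branch is chosen by that strategy iff it satisfies countably many
conditions, each in $\Gamma$.

Alternative (b) is the inadmissible case of uncountable cofinality. There $M$
is the diagonal operator of \cite[\S1]{pfa}. It provides a mouse witness to
whichever of the two $\Sigma_1$ statements ``$x\in A$'' and ``$x\notin A$'' is
verified first.

\begin{proof}[Proof of Lemma \ref{secondlem}]
Suppose not, and let $\beta$ be least such that $J_{\beta+1}(\RR)$ contains an
undetermined set. It suffices to find a good $\Lambda$ such that every set of
reals in $J_{\beta+1}(\RR)$ is projective in a member of $\Lambda$. Indeed,
each such set then lies in $\Game^n\Lambda$ for some $n$, and so is determined
by \ref{step}.

We use the usual construction of scales on countable unions and intersections.
It shows that if $\Gamma$ is closed under complements and each of its sets has
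a scale with norms in $\sigma(\Gamma)$, then the same is true of each set in
$\sigma(\Gamma)$.

\begin{case} $\beta=1$, that is, projective determinacy fails.\end{case}
Let $\Lambda=\sigma(\boldsymbol{\Pi}^1_1)$. The usual scales on
$\boldsymbol{\Pi}^1_1$ sets, and the leftmost branch scales on
$\boldsymbol{\Sigma}^1_1$ sets, have their norms in $\Lambda$. So (ii) holds.
By Mostowski absoluteness, each set in $\Lambda$ is captured by Jensen's
operator $J$ on a suitable cone.

\begin{case} Alternative (a) of \ref{cmifacts} holds.\end{case}
Let $\Lambda=\sigma(\Gamma)$. Then (i) and (ii) hold. Let $A\in\Lambda$ be a
Borel combination of sets $A_n\in\Gamma$, and choose pairs $(N_n,\Sigma_n)$
capturing them. Join the $\Sigma_n$ into one strategy, in which the first move
selects $n$. Let $F$ be the associated operator, on the cone above a real
coding the $N_n$, their terms and the Borel combination. Its graph is in
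$\Lambda$.

Let $M\models\ZFC$ be a countable $F$-premouse and let $x\in M[g]$. Then $M$
is closed under the $\Sigma_n$ and defines their restrictions. So a Boolean
valued genericity iteration inside $M$ gives an iterate $N_n'\in M$ such that
$x$ is generic for its extender algebra. Any such iterate decides correctly
whether $x\in A_n$. Hence $M[g]$ computes $\{n: x\in A_n\}$ uniformly, and so
$F$ captures $A$.

\begin{case} Alternative (b) of \ref{cmifacts} holds.\end{case}
Let $\Lambda=\boldsymbol{\Delta}_1(J_\beta(\RR))$. Then (i) holds because
$\mathrm{cof}(\beta)>\om$. Also (ii) holds, because a $\boldsymbol{\Sigma}_1$
norm on a $\boldsymbol{\Delta}_1$ set has $\boldsymbol{\Delta}_1$ relations.

Given $A\in\Lambda$, let $F$ be the operator given by $b\mapsto M(b)$. Having
a strategy in $J_\beta(\RR)$ is a $\Sigma_1$ property. So the graph of $F$ is
$\boldsymbol{\Sigma}_1(J_\beta(\RR))$, and as $F$ is total, it is in
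$\Lambda$. Let $N\models\ZFC$ be a countable $F$-premouse and let $x\in N[g]$.
For each large cardinal $\gamma$ of $N$, absorb $g$ into a collapse of
$N|\gamma$. Then the mouse $M(N|\gamma)\in N$ decides whether $x\in A$. So $F$
captures $A$.

\smallskip
In each case $\Lambda$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Since $\AD$ fails in $\lr$, Lemma \ref{secondlem} gives a Suslin operator $F$
such that $F^+$ is not total. Now apply Lemma \ref{firstlem}.
\end{proof}

\end{document}
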